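# Linear independence of Hurwitz zeta values and Dirichlet L-values over cyclotomic fields, Farey fractions, and difference equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we bound from below the dimension of the space spanned by the Hurwitz zeta values ζ(k, a/q) over number fields whose degree grows with q. Fix k ≥ 2. For a set of primes q of upper density one, more than q^{1/100} of the non-critical combinations of these values are linearly independent over the q-th cyclotomic field. A power lower bound also holds over all number fields of degree at most q^κ, for each κ < √5 − 1. For infinitely many composite q, we show that more than q^{1/10000} of the non-critical values L(k, χ) modulo q are linearly independent over a cyclotomic field containing all the character values and Gauss sums. These statements are not formal consequences of the Chowla–Milnor conjecture over ℚ. The proofs use an auxiliary polynomial in several Hurwitz functions, Farey fractions of two different orders, and a zero lemma for difference equations.

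## 1. Introduction

We study linear relations with algebraic coefficients among the numbers

$$\zeta(k,x)=\sum_{n\ge0}\frac1{(n+x)^k},\tag{1.1}$$

where k ≥ 2 is a fixed integer and x is rational. We write e(x) = exp(2πix), and we regard number fields as subfields of ℂ.

P. Chowla and S. Chowla [5] conjectured that the numbers ζ(2, a/p), 1 ≤ a < p, are linearly independent over ℚ when p is prime. Milnor [14] extended this to the φ(q) numbers ζ(k, a/q) with 1 ≤ a < q and (a, q) = 1.

The problem splits into two halves. The *critical* half consists of the values of

$$\zeta(k,x)+(-1)^k\zeta(k,1-x)=\frac{(-1)^{k-1}}{(k-1)!}\,\frac{d^{k-1}}{dx^{k-1}}\,\pi\cot\pi x.\tag{1.2}$$

The *non-critical* half consists of the values of the 1-periodic function

$$Z(x):=\zeta(k,\{x\})-(-1)^k\zeta(k,1-\{x\}),\qquad x\notin\mathbb Z.\tag{1.3}$$

The critical half is settled over ℚ by the following theorem [16].

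**Theorem 1.1 (Okada).** *Let q ≥ 3. The values of (1.2) at the φ(q)/2 reduced fractions a/q in (0, 1/2) are linearly independent over ℚ.*

Much less is known about Z. Lai and Li [12] showed that the ℚ-span of its values at the reduced fractions a/q has dimension ≫ log q. Jia Li [13] recently improved this as follows.

**Theorem 1.2 (Li).** *For fixed k and large q, that ℚ-span has dimension ≫ₖ (q/log q)^{1/2}.*

For a single modulus, Calegari, Dimitrov and Tang [3] proved the conjecture for k = 2 and q = 3.

Gun, Murty and Rath [9, 10] and Chatterjee, Gun and Rath [4] considered the same problem over number fields. The field ℚ(e(1/q)) is where it changes character. By (1.2), the φ(q)/2 independent numbers of Theorem 1.1 all lie on the single line (iπ)^k ℚ(e(1/q)). No lower bound over ℚ, not even the full Chowla–Milnor conjecture, formally prevents the non-critical half from collapsing in the same way.

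For k = 1, Baker's theorem rules out such a collapse. Murty and Murty [15] used it to prove that the values L(1, χ), for the even non-principal characters modulo q, are linearly independent over the algebraic numbers. For k ≥ 2 we know of no earlier result showing that the dimension over ℚ(e(1/q)) is unbounded as q varies.

We prove a power lower bound. For a number field K put

$$d(q,K):=\dim_K\ \operatorname{span}_K\{Z(a/q):1\le a<q\}.\tag{1.4}$$

**Theorem 1.3.** *Let k ≥ 2 and 1 ≤ κ < √5 − 1. There is a δ = δ(κ) > 0 such that the primes q satisfying*

$$d(q,K)>q^{\delta}\quad\text{for every number field }K\text{ with }[K:\mathbb Q]\le q^{\kappa}\tag{1.5}$$

*have upper density one among all primes. For κ = 1 one may take δ = 1/100. In particular, for these primes,*

$$d\bigl(q,\mathbb Q(e(1/q))\bigr)>q^{1/100}.\tag{1.6}$$

Next let λ(q) be the exponent of the group (ℤ/qℤ)^×, and put

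$$K_q:=\mathbb Q\bigl(e(1/(4q\lambda(q)))\bigr).\tag{1.7}$$

This field contains i, the values of all characters modulo q, and their Gauss sums. A character χ is *critical* if χ(−1) = (−1)^k, and *non-critical* otherwise. By (1.2), L(k, χ) ∈ π^k K_q for every critical χ modulo q.

**Theorem 1.4.** *Let k ≥ 2. For infinitely many q, the values L(k, χ) for the non-critical characters χ modulo q span a K_q-vector space of dimension greater than q^{1/10000}.*

A linearly independent set meets a line at most once. We therefore obtain the following.

**Corollary 1.5.** *For these q, more than q^{1/10000} − 1 non-critical characters χ modulo q satisfy L(k, χ)/π^k ∉ K_q.*

The exponents are far below the expected value 1, and the theorems say nothing about any prescribed modulus.

We now describe the ingredients of the proof.

The first is a count. There are about Q² fractions in (0, 1) with denominator at most Q, while the relevant fields have degree only about Q. An analytic function that vanishes at the integer translates of all these fractions is small enough to overcome that degree. We build such a function by Schneider's method [17], as a polynomial in t and in Hurwitz functions of t, 2t, …, Bt. Bombieri and Pila [2] use polynomials in a transcendental function in a similar way to count rational points.

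The second is the use of two orders of Farey fractions. Siegel's lemma gives exact zeros at the smaller order. At the larger order the values may be transcendental. There we replace Liouville's inequality by Dirichlet's approximation theorem, with a separate linear functional for each fraction.

The third is a zero lemma of the type due to Shidlovskii [18]. It takes the form of a linear identity over ℚ[t], and so it survives the application of those functionals.

Several devices come from work on odd zeta values. Siegel's lemma and the removal of harmonic denominators by a polynomial factor are used by Fischler [6]. Integer rescalings of the variable are used by Fischler, Sprang and Zudilin [8]. Difference equations provide non-vanishing in [7] and [13].

Section 2 introduces the functions and gives their analytic and arithmetic bounds. Section 3 proves the zero lemma, and Section 4 constructs the auxiliary function. Theorem 1.3 is deduced in Section 5 and Theorem 1.4 in Section 6. Section 7 writes out the case k = 2.

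## 2. Hurwitz functions on a strip

In this section we define the functions from which the auxiliary function is built, and we bound their sizes and denominators.

Fix integers k ≥ 2, m ≥ 1, B ≥ 1 and Q ≥ 2. The constants c₁, c₂, c₃, and those implied by O in this section, depend only on k and m. The parameter J is a multiple of 16 that tends to infinity after all other data are fixed. Put

$$\rho:=\binom{B+m}{m},\qquad\text{so that}\qquad B^m/m!\le\rho\le(2B)^m.\tag{2.1}$$

**Definition 2.1.** For 1 ≤ b ≤ B and 0 < Re t < J, let

$$F_b(t):=\zeta(k,bt)-(-1)^k\zeta(k,bJ+1-bt),\qquad \Pi_b(t):=\binom{bt-1}{bJ}.\tag{2.2}$$

For 0 ≤ l < BJ and μ ∈ ℤ_{≥0}^B with |μ| ≤ m, let

$$f_{l,\mu}(t):=\binom tl\prod_{b=1}^B\bigl(\Pi_b(t)^kF_b(t)\bigr)^{\mu_b}.\tag{2.3}$$

There are BJρ of these functions, and all are holomorphic in the strip.

The relation ζ(k, y) = y^{−k} + ζ(k, y + 1) has two consequences. First, if 0 < t < J and bt ∉ ℤ, then

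$$F_b(t)=Z(bt)-\sum_{i=1}^{bJ}\frac{\operatorname{sgn}(bt-i)}{(bt-i)^k}.\tag{2.4}$$

Second, F_b(t + 1) − F_b(t) = r_b(t), where

$$r_b(t):=-\sum_{i=0}^{b-1}\left(\frac1{(bt+i)^k}+\frac1{(bt+i-bJ)^k}\right).\tag{2.5}$$

We begin with the analytic bound.

**Lemma 2.2.** *On the disc |t − J/2| ≤ 3J/8 we have |f_{l,μ}(t)| ≤ e^{c₁BJ}.*

*Proof.* Both arguments of ζ in (2.2) have real part at least 2 on the disc, so |F_b(t)| ≤ 2. For complex y and any integer M ≥ |y| we have

$$\left|\binom yn\right|\le\binom{M+n}{n}\le2^{M+n}.\tag{2.6}$$

Apply this to the binomial coefficients in (2.2) and (2.3). ∎

The arithmetic bound is expressed in terms of the following lattice.

**Definition 2.3.** Let x ∈ (0, 1) be a reduced fraction with denominator q > B, so that bx ∉ ℤ for 1 ≤ b ≤ B. Let Λ_x ⊂ ℝ be the additive group generated by the numbers

$$Z(x)^{\nu_1}Z(2x)^{\nu_2}\cdots Z(Bx)^{\nu_B},\qquad\nu\in\mathbb Z_{\ge0}^B,\quad|\nu|\le m.\tag{2.7}$$

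It is free of finite rank D(x), and it contains 1. We fix a basis of Λ_x, independent of J. For w ∈ Λ_x, we write ‖w‖ for the largest absolute value of a coordinate of w.

For every number field K, the numbers Z(bx) lie in a K-vector space of dimension d(q, K). The numbers (2.7) therefore lie in one of dimension at most (d(q, K) + 1)^m. Hence

$$D(x)\le[K:\mathbb Q]\,\bigl(d(q,K)+1\bigr)^m.\tag{2.8}$$

The right-hand side does not depend on B.

**Lemma 2.4.** *Let x be as in Definition 2.3, with q ≤ Q. For large J there is a positive integer N_x ≤ Q^{c₂BJ} such that*

$$N_xf_{l,\mu}(t)\in\Lambda_x\qquad\text{and}\qquad\|N_xf_{l,\mu}(t)\|\le Q^{c_2BJ}\tag{2.9}$$

*for all l, μ and all t ∈ (x + ℤ) ∩ (0, J).*

*Proof.* For integers a and n ≥ 0, the number binom(a/q, n) is p-integral when p ∤ q. Since v_p(n!) ≤ n, it lies in q^{−2n}ℤ. Consequently an integer-valued polynomial of degree at most BJ maps q^{−1}ℤ into q^{−2BJ}ℤ.

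Let d := lcm(1, …, BJ), which is e^{O(BJ)}. For 1 ≤ i ≤ n we have the identity

$$\frac1{y-i}\binom{y-1}{n}=\frac1{i\binom ni}\binom{y-1}{i-1}\binom{y-i-1}{n-i},\tag{2.10}$$

and i·binom(n, i) divides lcm(1, …, n). Thus dΠ_b(t)/(bt − i) is an integer-valued polynomial for 1 ≤ i ≤ bJ.

Now let t ∈ (x + ℤ) ∩ (0, J). By (2.4) and the periodicity of Z,

$$\Pi_b(t)^kF_b(t)=u_bZ(bx)+v_b,\tag{2.11}$$

where

$$u_b=\Pi_b(t)^k,\qquad v_b=-\sum_{i=1}^{bJ}\operatorname{sgn}(bt-i)\left(\frac{\Pi_b(t)}{bt-i}\right)^k.$$

Both u_b and v_b become integers on multiplication by (dq^{2BJ})^k. By (2.6) and |bt − i| ≥ 1/q, both have size Q^{O(BJ)}.

Take N_x := q^{2BJ}(dq^{2BJ})^{km} and substitute (2.11) into (2.3). This expresses N_x f_{l,μ}(t) as a sum of at most 2^m of the numbers (2.7), with integer coefficients of size Q^{O(BJ)}. The coordinates of the numbers (2.7) do not depend on J, so (2.9) follows. ∎

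## 3. Difference equations and a zero lemma

In this section we eliminate the functions F_b between a polynomial and its shifts. The sign in (2.2) is needed for this step.

**Lemma 3.1.** *If γ₁, …, γ_B ∈ ℚ are not all zero, then no y ∈ ℚ(t) satisfies*

$$y(t+1)-y(t)=\sum_{b=1}^B\gamma_br_b(t).\tag{3.1}$$

*Proof.* Let b be the largest index with γ_b ≠ 0. Given a rational function, add up the coefficients of (t − τ)^{−k} in its partial fraction expansion over all τ ∈ −1/b + ℤ.

For the left side of (3.1) the sum is 0. If b′ < b, then r_{b′} has no pole in this class. By (2.5), the sum for r_b is −2b^{−k}. So the right side gives −2γ_b b^{−k} ≠ 0. ∎

**Remark.** With the opposite sign in (2.2), the two terms in (2.5) would have opposite signs and the lemma would be false. This agrees with the collapse of the critical half noted in Section 1.

Let S be the ring automorphism of ℚ(t)[Y₁, …, Y_B] given by

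$$t\longmapsto t+1,\qquad Y_b\longmapsto Y_b+r_b(t).\tag{3.2}$$

On substituting Y_b = F_b(t), it becomes the shift t ↦ t + 1.

**Lemma 3.2 (Zero lemma).** *Let P ∈ ℚ[t, Y₁, …, Y_B] be non-zero, of degree at most L in t and of total degree at most m in Y. There are polynomials R, A₀, …, A_{ρ−1} ∈ ℚ[t] with R ≠ 0 such that*

$$R=\sum_{n=0}^{\rho-1}A_n\,S^nP,\qquad\deg R\le\rho(L+e_0).\tag{3.3}$$

*Here e₀ depends only on k, m and B.*

*Proof.* Let 𝓜 be the ℚ(t)-span of P, SP, S²P, …. It is stable under S and has dimension h ≤ ρ. The polynomials P, …, S^{h−1}P form a basis.

We first show that 1 ∈ 𝓜, by an argument familiar from Karr's theory of summation [11]. Order the monomials in Y by total degree and then lexicographically. Choose a non-zero U ∈ 𝓜 whose leading monomial is as small as possible, and normalize its leading coefficient to be 1. Then SU has the same leading term. By minimality, SU − U = 0.

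Suppose that U has total degree g ≥ 1, and let U_g and U_{g−1} be its homogeneous parts of degrees g and g − 1. The coefficients of U_g are 1-periodic rational functions, hence constants. The terms of degree g − 1 in SU − U = 0 give

$$U_{g-1}(t+1,Y)-U_{g-1}(t,Y)+\sum_{b=1}^Br_b(t)\,\frac{\partial U_g}{\partial Y_b}=0.\tag{3.4}$$

Take the coefficient of a monomial that occurs in some ∂U_g/∂Y_b. The result contradicts Lemma 3.1. Hence U = 1.

We may therefore write 1 = Σ_{n<h} a_n SⁿP with a_n ∈ ℚ(t). Put

$$E(t):=\prod_{b=1}^B\ \prod_{i=0}^{\rho b-1}\bigl((bt+i)(bt+i-bJ)\bigr)^{km},\qquad e_0:=\deg E.\tag{3.5}$$

The degree e₀ does not depend on J. For n < ρ, the coefficients of E·SⁿP are polynomials in t of degree at most L + e₀.

Let R be a non-zero h × h minor of the coefficient matrix of E·P, …, E·S^{h−1}P. Then deg R ≤ ρ(L + e₀). Cramer's rule, applied to E = Σ a_n E·SⁿP, shows that A_n := Ra_n is a polynomial. Taking A_n = 0 for n ≥ h gives (3.3). ∎

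## 4. The auxiliary function

In this section we combine Lemmas 2.2, 2.4 and 3.2 to show that D(x) cannot be small on two large sets of fractions at once.

**Theorem 4.1.** *There is a constant C = C(k, m) with the following property. Let X₀ and X₁ be non-empty sets of reduced fractions in (0, 1) with denominators in (B, Q], and let D_i := max_{x∈X_i} D(x). Then the following three inequalities cannot all hold:*

$$B^{m+1}\ge C\,|X_0|\,D_0,\tag{4.1a}$$

$$|X_0|\ge C\,D_1\,B\log Q,\tag{4.1b}$$

$$|X_1|\ge C\,B^{m+1}.\tag{4.1c}$$

*Proof.* Suppose that they all hold, with C large. Let I := (7J/16, 9J/16). For each non-integer x, the set (x + ℤ) ∩ I has J/8 elements.

*Construction.* We seek integers z_{l,μ}, not all zero, such that

$$\Phi(t):=\sum_{l,\mu}z_{l,\mu}f_{l,\mu}(t)\tag{4.2}$$

vanishes on (X₀ + ℤ) ∩ I. Multiply each condition by N_x and take coordinates in Λ_x. By Lemma 2.4, this gives at most |X₀|D₀J/8 linear equations, with integer coefficients bounded by Q^{c₂BJ}.

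By (2.1) and (4.1a), the number BJρ of unknowns is at least twice the number of equations. Siegel's lemma gives a non-zero solution with |z_{l,μ}| ≤ BJρQ^{c₂BJ}.

Put H := Q^{c₃BJ}, with c₃ large. For large J, Lemmas 2.2 and 2.4 give

$$|\Phi(t)|\le H\quad\text{for }|t-J/2|\le3J/8,\tag{4.3}$$

$$N_x\le H,\qquad\|N_x\Phi(t)\|\le H\quad\text{for }x\in X_1,\ t\in(x+\mathbb Z)\cap I.\tag{4.4}$$

*Smallness.* Divide Φ by the product of the factors t − τ over the |X₀|J/8 prescribed zeros τ. We have |t − τ| ≥ 5J/16 on the boundary of the disc in (4.3), and |t − τ| ≤ J/8 on I. The maximum principle gives

$$|\Phi(t)|\le H\,(2/5)^{|X_0|J/8}\le H\,e^{-|X_0|J/10}\qquad\text{for }t\in I.\tag{4.5}$$

*Specialization.* Fix x ∈ X₁, and let ω₁, …, ω_D be the chosen basis of Λ_x, where D = D(x). Put M := ⌈4DH⌉. For large J we have M ≤ H². By Dirichlet's theorem there are integers 1 ≤ n_x ≤ M^D and p₁, …, p_D with

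$$|n_x\omega_i-p_i|\le1/M\qquad(1\le i\le D).$$

Define a ℚ-linear map T_x : ℚΛ_x → ℚ by T_x(ω_i) = p_i. For w ∈ Λ_x with ‖w‖ ≤ H, we then have

$$T_x(w)\in\mathbb Z\qquad\text{and}\qquad|T_x(w)-n_xw|\le\tfrac14.\tag{4.6}$$

For large J this applies to w = 1, and it gives T_x(1) = n_x ≠ 0.

By (4.4), it also applies to w = N_xΦ(t) for t ∈ (x + ℤ) ∩ I. For such w, (4.5) gives

$$|n_xw|\le H^{2D_1+2}e^{-|X_0|J/10}\le\exp\bigl(J(4c_3D_1B\log Q-|X_0|/10)\bigr).\tag{4.7}$$

By (4.1b), the right side is less than 1/2 for large J. The integer T_x(w) must therefore vanish. Thus

$$T_x(\Phi(t))=0\qquad\text{for all }x\in X_1,\ t\in(x+\mathbb Z)\cap I.\tag{4.8}$$

*Counting zeros.* We have Φ(t) = P(t, F₁(t), …, F_B(t)), where

$$P(t,Y):=\sum_{l,\mu}z_{l,\mu}\binom tl\prod_{b=1}^B\bigl(\Pi_b(t)^kY_b\bigr)^{\mu_b}.\tag{4.9}$$

This polynomial is non-zero, and its degree in t is at most L := (km + 1)BJ. Take R and A_n from Lemma 3.2.

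Let x ∈ X₁ and t ∈ x + ℤ, with both t and t + ρ − 1 in I. No r_b has a pole on x + ℤ, so (3.3) gives

$$R(t)=\sum_{n=0}^{\rho-1}A_n(t)\,\Phi(t+n).\tag{4.10}$$

The numbers R(t) and A_n(t) are rational. Applying T_x to (4.10) and using (4.8), we obtain n_xR(t) = 0.

Hence the non-zero polynomial R has at least |X₁|(J/8 − ρ) distinct zeros, and so

$$|X_1|\,(J/8-\rho)\le\rho\bigl((km+1)BJ+e_0\bigr).\tag{4.11}$$

Divide by J and let J → ∞. By (2.1),

$$|X_1|\le 8(km+1)2^mB^{m+1}.$$

This contradicts (4.1c). ∎

## 5. The Hurwitz zeta form of the dimension bound

In this section we choose the parameters in Theorem 4.1 and prove Theorem 1.3.

**Definition 5.1.** An integer q ≥ 2 is *(m, θ)-degenerate* if some number field K satisfies

$$[K:\mathbb Q]\,\bigl(d(q,K)+1\bigr)^m\le2^mq^{\theta}.\tag{5.1}$$

If [K : ℚ] ≤ q^κ and d(q, K) ≤ q^δ, then q is (m, θ)-degenerate for every θ ≥ κ + mδ.

**Lemma 5.2.** *Let m ≥ 10, θ ≥ 1 and 0 < σ ≤ 2 satisfy*

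$$(\sigma+\theta)\left(\theta+\frac{\sigma}{m+1}\right)<\sigma^2.\tag{5.2}$$

*Let 𝓕(X) be the set of reduced fractions in (0, 1) whose denominator is (m, θ)-degenerate and lies in (X^{1/2}, X]. Then it is impossible that |𝓕(X)| ≥ X^{σ−o(1)} as X → ∞.*

*Proof.* By (5.2) we can choose α with

$$\frac1\sigma\left(\theta+\frac\sigma{m+1}\right)<\alpha<\frac\sigma{\sigma+\theta}.$$

Then 1/2 < α < 1. Choose β slightly less than σ/(m + 1), and choose η > 0 small, so that

$$(\sigma+\theta)\alpha<(m+1)\beta<\sigma,\qquad\theta+\beta<\sigma\alpha-\eta.\tag{5.3}$$

Suppose that the stated lower bound holds. For large Q take

- B := ⌊Q^β⌋;
- X₁ := 𝓕(Q);
- X₀ := a subset of 𝓕(Q^α) with ⌊Q^{σα−η}⌋ elements.

Since β < 2/11 < α/2, all denominators lie in (B, Q]. By (2.8) and (5.1), we have D₀ ≤ 2^m Q^{αθ} and D₁ ≤ 2^m Q^θ.

For large Q, the first inequality in (5.3) gives (4.1a), the second gives (4.1c), and the third gives (4.1b). This contradicts Theorem 4.1. ∎

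*Proof of Theorem 1.3.* Take σ = 2. Since κ < √5 − 1, we have (2 + κ)κ < 4. We can therefore choose m ≥ 10 and δ > 0, depending only on κ, so that θ := κ + mδ satisfies (5.2).

For κ = 1 take m = 10 and δ = 1/100. Then θ = 11/10, and the left side of (5.2) is

$$\frac{31}{10}\cdot\frac{141}{110}=\frac{4371}{1100}<4.\tag{5.4}$$

Every prime that violates (1.5) is (m, θ)-degenerate. Suppose that the primes satisfying (1.5) have upper density less than one. Then for some ε > 0 and all large X, there are at least επ(X) degenerate primes up to X.

For large X, at least half of these primes exceed εX/4. Each such prime q contributes q − 1 fractions to 𝓕(X). Thus |𝓕(X)| ≥ X^{2−o(1)}, contrary to Lemma 5.2. ∎

## 6. The L-function form of the dimension bound

In this section we apply Lemma 5.2 to moduli for which K_q has degree q^{1+o(1)}. We construct them by Erdős's device of multiplying primes p for which p − 1 has only small prime factors. We need the following result from [1], which is proved there with 0.2961 in place of 0.3.

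**Theorem 6.1 (Baker–Harman).** *There is a constant A such that, for large y, at least y/(log y)^A primes p ≤ y have the property that p − 1 has no prime factor greater than y^{0.3}.*

**Lemma 6.2.** *As X → ∞, there are at least X^{2/3−o(1)} integers q ≤ X such that, uniformly,*

$$\varphi(q)\ge X^{1-o(1)}\qquad\text{and}\qquad\lambda(q)\le X^{o(1)}.\tag{6.1}$$

*Proof.* Put y := (log X)³ and r := ⌊log X/log y⌋. Let 𝓟 be the set of primes in Theorem 6.1 that exceed y/(log y)^{A+1}. Then |𝓟| = y^{1−o(1)}.

Let q run over the products of r distinct primes from 𝓟. The number of these products is at least

$$(|\mathcal P|/r)^r=X^{2/3-o(1)}.$$

Each satisfies q ≤ X and φ(q) ≥ (y^{1−o(1)})^r = X^{1−o(1)}.

The number λ(q) is the least common multiple of the integers p − 1 for p | q. It is thus a product of at most y^{0.3} prime powers, each at most y. Hence

$$\log\lambda(q)\le(\log X)^{0.9}\log y=o(\log X).\qquad∎$$

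*Proof of Theorem 1.4.* Let V_q be the K_q-span of the non-critical values L(k, χ) modulo q. We first check that

$$d(q,K_q)\le\dim_{K_q}V_q.\tag{6.2}$$

Given 1 ≤ a < q, write a/q = a′/q′ in lowest terms. Orthogonality of characters gives

$$Z(a/q)=\frac{2\,q'^{\,k}}{\varphi(q')}\sum_{\substack{\psi\bmod q'\\ \psi(-1)=(-1)^{k+1}}}\overline{\psi(a')}\,L(k,\psi).\tag{6.3}$$

If χ is the character modulo q induced by ψ, then

$$L(k,\chi)=L(k,\psi)\prod_{p\mid q}\bigl(1-\psi(p)p^{-k}\bigr),$$

and the product is a non-zero element of K_q. Thus Z(a/q) ∈ V_q, which proves (6.2).

Now suppose that dim V_q ≤ q^{1/10000} for all large q. Take m = 99, σ = 5/3 and θ = 1.015. The left side of (5.2) is less than 2.77, and the right side is 25/9 > 2.77.

For large X, each q from Lemma 6.2 exceeds X^{1/2} and satisfies

$$[K_q:\mathbb Q]\le4q\lambda(q)\le q^{1.005}.$$

Since 1.005 + 99/10000 < θ, inequality (6.2) shows that each such q is (m, θ)-degenerate. Each contributes φ(q) fractions to 𝓕(X). Hence |𝓕(X)| ≥ X^{5/3−o(1)}, contrary to Lemma 5.2. ∎

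## 7. The case k = 2

In this section we restate our two theorems in weight two, where the non-critical characters are the odd ones. Let

$$\mathrm{Cl}_2(\vartheta):=\sum_{n\ge1}\frac{\sin n\vartheta}{n^2}$$

be Clausen's function. Finite Fourier inversion gives

$$\zeta(2,a/q)-\zeta(2,1-a/q)=2iq\sum_{c=1}^{q-1}e(-ac/q)\,\mathrm{Cl}_2(2\pi c/q).\tag{7.1}$$

The span of the Clausen values over ℚ(e(1/q)) therefore has dimension at least d(q, ℚ(e(1/q))). Theorem 1.3 gives the first corollary below, and Theorem 1.4 gives the second.

**Corollary 7.1.** *For a set of primes q of upper density one, more than q^{1/100} of the numbers*

$$\mathrm{Cl}_2(2\pi c/q),\qquad1\le c\le(q-1)/2,$$

*are linearly independent over ℚ(e(1/q)).*

**Corollary 7.2.** *For infinitely many q, more than q^{1/10000} of the numbers L(2, χ), with χ odd modulo q, are linearly independent over the field generated by e(1/q) and the values of all characters modulo q.*
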